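\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\gb}{\bar g}
\newcommand{\gt}{\tilde g}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Backward uniqueness for Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a three-dimensional singular Ricci flow is determined, up to coverings, by any nonempty open subset of any one of its time slices. No assumption is made on the number or the type of the singularities. In particular, the flow cannot lose holonomy or gain local symmetry in passing through a singularity. The proof continues the flow in complex time part of the way around each singular time.
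\end{abstract}
\maketitle

\section{Introduction}

This paper concerns solutions of the Ricci flow
\begin{equation}\label{eq:rf}
\partial_t g=-2\Rc(g)
\end{equation}
which start on a closed three-manifold and are continued through their singularities. The continuation is a \emph{singular Ricci flow} in the sense of Kleiner and Lott \cite{KL}. This is a spacetime $\M$ whose time slices $\M_t$ are smooth but possibly incomplete and disconnected. Equation \eqref{eq:rf} holds along the \emph{worldlines}, the integral curves of a time vector field. Forward in time the theory is complete \cite{KL,BK}.

\begin{theorem*}[Kleiner--Lott, Bamler--Kleiner]
Every closed orientable Riemannian three-manifold is the initial slice of a singular Ricci flow, which is unique up to isometry.
\end{theorem*}

While the flow is smooth, its future also determines its past. Kotschwar proved that complete solutions of bounded curvature cannot merge \cite{K1} and that their restricted holonomy cannot contract \cite{K2}. At a singularity there is reason to doubt such statements. Necks pinch, open sets are swallowed by caps whose curvature grows faster than the Type I rate, and whole components disappear. Is the information they carried lost to the part of the manifold that remains?

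Our main result is that none of it is lost.

\begin{theorem}\label{thm:main}
Let $\M$ and $\M'$ be singular Ricci flows whose initial slices $(M,g_0)$ and $(M',g_0')$ are closed, connected, orientable three-manifolds. Suppose that, for some $T>0$, there is an isometry $\phi$ from a nonempty open subset of $\M_T$ onto an open subset of $\M'_T$. Then $\phi$, transported along worldlines, is an isometry at every earlier time, wherever it is defined. Moreover, the universal covers of $(M,g_0)$ and $(M',g_0')$ are isometric.
\end{theorem}

A flow and its finite covers are locally isometric, so the passage to universal covers is necessary. If $M$ and $M'$ are simply connected, the two spacetimes are isometric by \cite{BK}. The open set may lie in any component of $\M_T$: a small sphere which has pinched off and is about to become extinct still determines the geometry of the manifold it came from.

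In dimension three, the theorem of \cite{K2} and its analog for isometries therefore hold across all singularities.

\begin{corollary}\label{cor:hol}
Let $\M$ be as above and let $O$ be a nonempty connected open subset of some $\M_T$. Then $\Hol^0(g_0)$ is conjugate to a subgroup of $\Hol^0(O)$, and the Lie algebra of Killing fields of $O$ embeds in that of the universal cover of $(M,g_0)$. If $O$ is locally reducible, locally homogeneous, or of constant curvature, then so is $g_0$.
\end{corollary}

Both statements follow from a theorem about a single flow. Along a worldline, choose an orthonormal frame evolving by $\partial_te_i=\Rc(e_i)$, and let $J_k$ be the array of components of $\nabla^k\Rm$ in this frame. We write $\tau=T-t$ throughout.

\begin{theorem}\label{thm:sector}
Let $\M$ be as above, $T>0$, and $x_0\in\M_T$. There are $\theta_*>\pi/2$ and $\tau_*>0$ such that the functions $J_k(\tau)$ along the worldline of $x_0$ extend holomorphically to the sector
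\[
\{0<|\tau|<\tau_*,\ |\arg\tau|<\theta_*\},
\]
and satisfy $|J_k(\tau)|\le C_k|\tau|^{-1-k/2}$ there.
\end{theorem}

The point is that the opening of the sector exceeds $\pi$, even when $T$ is a singular time. Section \ref{sec:mot} explains why one should expect this, and Section \ref{sec:red} deduces Theorem \ref{thm:main} and Corollary \ref{cor:hol} from it. In Section \ref{sec:neck} we show that every neck which pinches at an end of $\M_T$ has a profile of finite order. In Section \ref{sec:approx} we use the profiles to build an approximate solution along complex paths in time. Section \ref{sec:lin} treats the linearized equation, for which the main step is a Liouville theorem on a complexified Bryant soliton. The proof is completed in Section \ref{sec:proof}.

Earlier backward-uniqueness theorems at singular times use Carleman estimates and prescribe the form of the singularity. For the Ricci flow, these include the work of Kotschwar and Wang on asymptotically conical shrinkers \cite{KW} and of Kotschwar on flows terminating in cones \cite{K5}. For the mean curvature flow, Daniels-Holgate and Hershkovits \cite{DH} treat closed flows with asymptotically conical singularities. With Sz\'ekelyhidi \cite{DHS}, they treat the conjugate linearized equation at nondegenerate cylindrical singularities.

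Our argument borrows several ideas. Complex detours around a blow-up time go back to Masuda \cite{Ma}, and the role of the opening $\pi$ is familiar from Borel summability for the heat equation \cite{LMS}. Analyticity at regular times is due to Kotschwar \cite{K4}. Our approximate solution follows the matched asymptotics of Angenent, Isenberg and Knopf \cite{AIK}, and our weights are modeled on those of \cite{BK}. The analysis of necks in a local harmonic map gauge has a close precedent in the work of Bamler and Lai \cite{BL}, although we do not use their results.

\section{Motivation: going around a neckpinch}\label{sec:mot}

This section is heuristic and is not used in the proofs.

If two solutions of a parabolic equation agree near $x_0$ at time $T$, local arguments show only that their difference at $x_0$ is $O(e^{-c/\tau})$. Global information is needed to go further. The function $e^{-c/\tau}$ is bounded for $|\arg\tau|\le\pi/2$, but no nonzero function with this decay is bounded on a wider sector. So it is enough to continue each flow separately to a wider sector. The two flows never have to be compared near their singularities.

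Consider a thin neck $dz^2+2w\,g_S$, where $g_S$ is the unit round metric on $S^2$. To leading order $\partial_tw=-1$, and a neck which pinches at $z=0$ should look like
\[
w\approx\tau+z^m .
\]
If $m$ is even, $w$ has no real zero unless $\tau\le0$. We may then let $\tau$ spiral slowly inward. The equation stays parabolic while both $|\tau|$ and $\re\tau$ decrease, and this carries us slightly beyond $\arg\tau=\pm\pi/2$.

If $m$ is odd, the neck is closed off near $z=-\tau^{1/m}$ by a Bryant soliton of curvature about $\tau^{-2+2/m}$. In complex time the tip moves off the real $z$-axis, and we must follow it along a complex contour. At the scale of the soliton, time then advances in a direction of argument about $-(1-2/m)\arg\tau$. Because $m$ is finite, this direction is still parabolic when $|\arg\tau|$ slightly exceeds $\pi/2$.

There are thus two things to prove: that the order $m$ is always finite, and that the Bryant soliton is stable in complex time directions.

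\section{Backward uniqueness as a problem of analytic continuation}\label{sec:red}

\subsection{Some preliminaries}
The normalization of the initial metric in \cite{KL} can be arranged by scaling, and we ignore it. We use the following properties of a singular Ricci flow, for which see \cite[Sections 1, 5 and 7]{KL}.
\begin{enumerate}
\item[(F1)] The scalar curvature $R$ is bounded below and proper on $\M_{[0,T]}$. In particular, a worldline continues for as long as $R$ is bounded along it. On $\M_{[T/2,T]}$ we have $|\nabla^k\Rm|\le C_k(1+|R|)^{1+k/2}$, and the injectivity radius is at least $c(1+|R|)^{-1/2}$.
\item[(F2)] If $x_i\in\M_{[0,T]}$ and $R(x_i)\to\infty$, the flows rescaled by $R(x_i)$ subconverge smoothly, on backward parabolic neighborhoods of $x_i$, to a $\kappa$-solution.
\item[(F3)] In each component of each slice, all but finitely many points have worldlines which extend back to time $0$.
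\end{enumerate}
By Brendle's theorem \cite{Br2}, a noncompact three-dimensional $\kappa$-solution is a shrinking round cylinder, a quotient of one, or a Bryant soliton.

We will also need a crude forward estimate, based on a PDE-ODE system of the kind used in \cite{K1,K2}. Let $\gt(t)$ be a Ricci flow on a manifold $O$ for $t\in[t_0,t_0+A\rho^2]\subset[T/2,T]$, where $\rho\le1$. Assume that $|\tilde\nabla^k\widetilde{\Rm}|\le A'\rho^{-2-k}$ for $k\le12$. Identify $O$ with an open subset of $\M_{t_0}$, extend the identification along worldlines, and set
\[
e=\sum_{k\le10}\Big(\rho^k|\tilde\nabla^k(g-\gt)|+\rho^{k+2}|\nabla^k\Rm-\tilde\nabla^k\widetilde{\Rm}|\Big).
\]

\begin{lemma}\label{lem:comp}
There is a constant $C$, depending only on $\M$, $T$ and upper bounds for $A$ and $A'$, with the following property. Suppose that $B=B_{\gt(t_0)}(x,d)$ has compact closure in $O$ and that
\[
\eta:=\sup_Be(\cdot,t_0)+\exp(-d/C\rho)\le1/C .
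\]
Then the worldline of $x$ exists on the whole time interval, and $e\le C\eta$ along it.
\end{lemma}

\begin{proof}
Scale so that $\rho=1$. By iteration it suffices to treat a short time interval. By (F1), the worldlines through $B$ then exist, the derivatives of the curvature are bounded along them, and $e$ stays bounded. Let $\mathbf X$ be the collection of curvature differences in $e$, and $\mathbf Y$ the collection of derivatives of $g-\gt$. Subtracting the evolution equations gives
\[
|(\partial_t-\tilde\Delta)\mathbf X|+|\partial_t\mathbf Y|\le C(|\mathbf X|+|\mathbf Y|).
\]
Let $r$ be a smoothing of the distance from $x$ with bounded gradient and Hessian. For large $C'$, the function $Ce^{C'(t-t_0)}(\sup_Be(\cdot,t_0)+e^{r-d})$ exceeds $|\mathbf X|$ and $|\mathbf Y|$ on the parabolic boundary. By the displayed inequality, neither can touch it for a first time in the interior.
\end{proof}

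\subsection{Reduction to Theorem \ref{thm:sector}}

\begin{lemma}\label{lem:flat}
Let $J_k$ and $J_k'$ be the curvature arrays along worldlines in two Ricci flows, each smooth near its worldline up to and including time $T$. If $J_k=J_k'$ at $\tau=0$ for all $k$, then $|J_k-J_k'|\le C_ke^{-c/\tau}$ for small $\tau>0$.
\end{lemma}

\begin{proof}
By the local form of Bando's estimates \cite{K3}, $|J_k|+|J'_k|\le C^{k+1}k!$ uniformly for small $\tau\ge0$. In the evolving frame, the commutator of the heat operator with $\nabla$, applied to a tensor $V$ of rank $r$, is a sum of $O(r)$ contractions of $\Rm\otimes\nabla V$ (see \cite[Section 4]{K2}). Hence
\begin{equation}\label{eq:jets}
\frac{d}{dt}J_k=\operatorname{tr}J_{k+2}+\sum_{i=0}^kB_{k,i}(J_i,J_{k-i}),\qquad |B_{k,i}|\le C(k+1)^2\binom ki,
\end{equation}
where the $B_{k,i}$ are universal sums of contractions. Put $d_r=\sum_k|J_k-J_k'|r^k/k!$. For a small $r_0$ and $r'<r\le r_0$, \eqref{eq:jets} gives
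\[
d_{r'}(\tau)\le C(r-r')^{-2}\int_0^\tau d_r .
\]
Applying this $n$ times with equal decrements, we find $d_{r_0/2}(\tau)\le C(Cn^2\tau)^n/n!$. Now take $n\approx c/\tau$.
\end{proof}

\begin{lemma}[Watson]\label{lem:watson}
Let $f$ be holomorphic and polynomially bounded in $1/|\tau|$ on a sector as in Theorem \ref{thm:sector}. If $|f|\le Ce^{-c/\tau}$ for real $\tau$, then $f\equiv0$.
\end{lemma}

\begin{proof}
After multiplying by a power of $\tau$, we may assume $f$ is bounded. The two-constants theorem gives $|f|\le Ce^{-c'/|\tau|}$ for small $\tau$ with $|\arg\tau|\le\pi/2$. So $\log|f|$ is not integrable on the boundary of a small half-disc, which forces $f\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:sector}]
Suppose the worldlines of $x$ and $\phi(x)$ are both defined on $[t_0,T]$. Choose frames which correspond under $d\phi$ at time $T$. Let $t_1\ge t_0$ be the least time such that $J_k=J_k'$ on $[t_1,T]$ for all $k$. If $t_1>t_0$, then Theorem \ref{thm:sector} and the two lemmas, applied at time $t_1$, extend the agreement to earlier times. So $t_1=t_0$. The two frames then satisfy the same linear equation $\partial_te_i=\sum_jR_{ij}e_j$, so they correspond under $d\phi$ throughout $[t_0,T]$. This proves the first assertion.

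By (F3), $\phi$ can be transported back to time $0$ on some connected open set. For small $t>0$ the two slices are closed and real-analytic, so $\phi$ extends to an isometry $\tilde\phi_t$ of their universal covers. By forward uniqueness \cite{CZ}, $\tilde\phi_t$ remains an isometry at slightly later times. It is therefore independent of $t$, and it is an isometry at $t=0$ by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hol}, assuming Theorem \ref{thm:sector}]
Choose $x\in O$ whose worldline reaches time $0$. By the last proof, the local flow of a Killing field near $x$ extends to isometries of the universal cover of $(M,g_0)$. This gives the embedding of Lie algebras. It also gives the assertions on homogeneity, since an isometry group with an open orbit is transitive, and on constant curvature, where the algebra has dimension six.

A connected subgroup of $SO(3)$ is determined by its fixed vectors. Suppose that $\Hol^0_x(O)$ fixes the frame vector $e_1$, and let $\Pi$ delete all components with an index equal to $1$. Then $J_k=\Pi J_k$ at time $T$. The system \eqref{eq:jets} preserves the range of $\Pi$, so the proof of Lemma \ref{lem:flat} applies to $J_k-\Pi J_k$. As above, $J_k=\Pi J_k$ at all earlier times. For small $t>0$ the metric is analytic, so the curvature and its derivatives generate the holonomy algebra, and $\Hol^0(g(t))$ fixes $e_1(t)$. Finally, $\Hol^0(g_0)\subset\Hol^0(g(t))$ by \cite[Theorem 1.1]{K2}.
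\end{proof}

In proving Theorem \ref{thm:sector} we may assume that \emph{no slice contains an embedded $\mathbb{RP}^2$}. Indeed, if $M$ has $k$ prime summands $\mathbb{RP}^3$, the cover given by the natural map $\pi_1(M)\to\mathbb Z_2^k$ has none. By (F3), flowing back to time $0$ maps the complement of a closed codimension-three submanifold of $\M$ to $M$. So this cover pulls back, and extends to a finite cover of $\M$ which still satisfies (F1)--(F3). An $\mathbb{RP}^2$ in one of its slices could be moved off the exceptional worldlines and flowed back to time $0$, which is impossible.

\section{The profile of a pinching neck}\label{sec:neck}

\subsection{Notation and statement}
Let $\Sc$ be the union of the noncompact components of $\M_T$. Let $\nu$ be the least eigenvalue of $\Rc$ divided by $R$. The next lemma is a form of the neck stability of \cite[Section 6]{KL}.

\begin{lemma}\label{lem:horn}
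There are positive constants $\nu_0$, $\tau_1$, $R_1$ such that the following hold.
\begin{enumerate}
\item[(a)] If $x_i\in\Sc$ and $R(x_i)\to\infty$, then along a subsequence there are points $x_i'$ within distance $CR(x_i)^{-1/2}$ of $x_i$ with $\nu(x_i')\le\nu_0$ and $R(x_i')\to\infty$.
\item[(b)] If $x\in\Sc$, $\nu(x)\le\nu_0$ and $R(x)\ge R_1$, the worldline of $x$ is defined on $[T-\tau_1,T]$, and $\tau R\le5/4$ along it.
\item[(c)] If $p$ is a limit of such worldlines with $R(x)\to\infty$, then $p$ is defined on $[T-\tau_1,T)$, and $(\M_t,\tau^{-1}g,p)$ converges smoothly to $dz^2+2g_S$ as $t\to T$.
\end{enumerate}
\end{lemma}

\begin{proof}
A blow-up limit along worldlines which end in $\Sc$ is not compact. Otherwise the component would have positive curvature, and would remain compact until it vanished. So the limit is a cylinder or a Bryant soliton.

On the cylinder, $\nu=0$ and $\partial_tR^{-1}=-1$. On the soliton $\nu>0$, while $\nu\to0$ and $\partial_tR^{-1}\to-1$ at infinity, and worldlines other than the tip run to infinity backward in time. This gives (a).

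Choose $\nu_0$ so that, in both models, $|\partial_tR^{-1}+1|\le1/10$ along the past of any point with $\nu\le\nu_0$. Given $\eta>0$ there is $A(\eta)$ such that $\nu\le\eta/2$ once one has gone back from such a point for a time $A(\eta)/R$ or more. By (F2), the same holds in $\M$ at points of large curvature over bounded rescaled times, with $1/5$ and $\eta$ in place of $1/10$ and $\eta/2$. Iterating this with $\eta=\nu_0$ gives
\[
|R^{-1}(t)-R^{-1}(T)-\tau|\le\tau/5,
\]
and hence (b).

The times used in the iteration have $\nu\le\nu_0$, and their successive curvatures have bounded ratios. Starting from these times with smaller $\eta$, we see that $\nu\to0$ along $p$. So all blow-up limits along $p$ are cylinders, $\partial_tR^{-1}\to-1$, and $\tau R\to1$.
\end{proof}

Let $\Pc$ be the set of worldlines in (c). By (F1), it is a compact subset of $\M_{T-\tau_1}$.

A \emph{chart} at time $t$ is an embedding $\Phi_t$ of $S^2\times I$ in $\M_t$, where $I$ is an interval with coordinate $z$. We write
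\[
\Phi_t^*g=a\,dz^2+\sqrt\tau\,(b\otimes dz+dz\otimes b)+2\tau\gamma,\qquad u=(a-1,\ b,\ \gamma-g_S),
\]
and regard $u$ as a function of $z$ with values in the $C^{2,1/2}$ sections of a fixed bundle over $S^2$. A superscript $0$ denotes the average over $SO(3)$, and $\perp$ denotes the remainder. Thus $u^0=(a^0-1,0,Ug_S)$ for scalar functions $a^0(z)$ and $U(z)$.

\begin{proposition}\label{prop:profile}
For each $p\in\Pc$ there are an integer $m\ge2$, a number $y_0>0$, lengths $L(\tau)=\tau^{1/m+o(1)}$ with $L/\sqrt\tau\to\infty$, and charts $\Phi_t$ with $p$ at $z=0$, for which the following holds. In the variable $y=z/L$, the function $u$ extends holomorphically to $|y|<10y_0$. Uniformly there, as $\tau\to0$,
\[
a^0\to1,\qquad U\to y^m,\qquad u^\perp\to0 .
\]
If $m\ge3$, then $|u^\perp|\le C\tau^{\frac12-\frac1{2m}}$.
\end{proposition}

\subsection{The equation on a neck}
We move the charts by $\partial_t\Phi=\Phi_*V$ relative to the worldlines, so that $G=\Phi^*g$ satisfies $\partial_tG=-2\Rc(G)+\Lie_VG$. Here
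\[
V^k=G^{ij}\big(\Gamma(G)_{ij}^k-\bar\Gamma_{ij}^k\big)+\frac1{2\tau}(\nabla^{S}f)^k,
\]
$\bar\Gamma$ is the connection of the round cylinder, and $f(\cdot,z)$ is the projection of $\frac12\operatorname{tr}\gamma(\cdot,z)$ onto the first spherical harmonics. The first term is DeTurck's vector field. The second is of lower order and damps the M\"obius transformations. Both are invariant under affine changes of $z$.

With $s=-\log\tau$, the equation takes the form
\begin{equation}\label{eq:u}
\partial_su=\mathsf M'u+\Nc(u)+\Zc(u).
\end{equation}
It is analytic in $u$ and $SO(3)$-equivariant. The operator $\Zc$ collects the terms containing a $z$-derivative, which always occurs as $\sqrt\tau\,\partial_z$. The remaining terms have linear part $\mathsf M'$ and nonlinear part $\Nc$.

Without the damping, the linear part would be the operator $\mathsf M$ which acts on the three components as $\frac12\Delta_L$, $\frac12\Delta_L+\frac12$ and $\frac12\Delta_L+1$. Here $\Delta_L$ is the Lichnerowicz Laplacian of $S^2$, which equals $-l(l+1)$ on tensor harmonics of degree $l$. Hence
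\begin{equation}\label{eq:spec}
\mathsf M\le1\ \text{ on invariant sections},\qquad \mathsf M\le0\ \text{ on their complement}.
\end{equation}
On the complement the kernel consists of the sections $(0,0,fg_S)$ with $l=1$, and the damping moves this eigenvalue to $-1$. So $\mathsf M'$ is $0$ on $a^0$, is $1$ on $U$, and is at most $-1/2$ on $u^\perp$. We use an equivalent $C^{2,1/2}$ norm for which $|e^{s\mathsf M'}u^\perp|\le e^{-s/2}|u^\perp|$.

For the rest of this section, put $s_j=3j$, $\tau_j=e^{-3j}$ and $t_j=T-\tau_j$ for large $j$. For functions of $s$, $|u|$ denotes the parabolic $C^{2,1/2}$ norm on $S^2\times[s_j,s_{j+1}]$, and right-hand sides are measured in $C^{0,1/2}$. For $O\subset\mathbb C$, let $|u|_O$ be the supremum over $z\in O$, and let $O^{\mu}$ be the set of points at distance more than $\mu$ from $\mathbb C\setminus O$.

Round cylinders solve $\partial_sa^0=0$ and $\partial_sU=U$ exactly, so $\Nc(u^0)=0$. By equivariance, the derivative of $\Nc^0$ vanishes at $u^0$. So for small $u$ and $v$,
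\begin{equation}\label{eq:N}
\begin{split}
|\Nc(u)-\Nc(v)|&\le C(|u|+|v|)|u^\perp-v^\perp|+C(|u^\perp|+|v^\perp|)|u-v|,\\
|\Nc^0(u)-\Nc^0(v)|&\le C(|u^\perp|+|v^\perp|)|u-v| .
\end{split}
\end{equation}
Also $\Zc(0)=0$ and $\Zc^\perp(u^0)=0$. If $u$ and $v$ are small and holomorphic on $O$, and $\mu\ge\sqrt{\tau_j}$, Cauchy's estimates give
\begin{equation}\label{eq:Z}
|\Zc(u)-\Zc(v)|_{O^\mu}\le C\mu^{-1}\sqrt{\tau_j}\,|u-v|_O .
\end{equation}

We will repeatedly iterate this estimate as follows. Take $\mu=\tau_j^{9/20}$, and suppose that a bounded function $w$ satisfies $|w|_{O^\mu}\le|f|_O+C\tau_j^{1/20}|w|_O$ for all subdomains $O$. After $\tau_j^{-1/20}$ applications we obtain
\begin{equation}\label{eq:it}
|w|_{O^-}\le2|f|_O+C\epsilon_j,\qquad\epsilon_j=\exp(-\tau_j^{-1/20}).
\end{equation}
Here and below, $O^-$ is $O$ with a margin $C\tau_j^{2/5}$ removed.

\subsection{Holomorphic charts}
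Let $Q$ be the union of the discs with center $x\in(-1,1)$ and radius $(1-|x|)/2$, and put $Q(r)=rQ$. The domain $Q$ is convex. Let $\zeta$ be its Riemann map onto the unit disc, with $\zeta(0)=0$. Estimating hyperbolic length along segments from $0$ gives
\begin{equation}\label{eq:riem}
|\zeta|\le1-\eta^{C}\quad\text{on }Q(1-\eta),\qquad0<\eta\le\tfrac12 .
\end{equation}
By the Schwarz lemma, a function on $Q$ which is bounded by $\ve$ and vanishes at $0$ is bounded by $\ve|\zeta|$.

\begin{lemma}\label{lem:charts}
Fix $p\in\Pc$ and a small $\ve>0$. For all large $j$ there are radii $r_j$ and charts on $[t_j,t_{j+1}]$ in which \eqref{eq:u} holds. At time $t_j$, the $j$th chart arises from the previous one by the affine change of $z$ which puts $p$ at $z=0$ and makes $a^0(0)=1$. Its initial value $u_j$ is holomorphic on $Q(r_j)$. With
\[
\delta_j=\sqrt{\tau_j}/r_j,\qquad\sigma_j=|u_j^\perp|_{Q(r_j)}+\delta_j^{1/2},
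\]
the following hold.
\begin{enumerate}
\item[(a)] On $Q((1-\sigma_j^{1/2})r_j)\times[t_j,t_{j+1}]$, $u$ is holomorphic in $z$, and
\begin{equation}\label{eq:step}
|a^0-a^0_j|+|U-(\tau_j/\tau)U_j|+|u^\perp|\le C\sigma_j^{1/2}.
\end{equation}
The same estimate holds for $u_{j+1}$, and $|u^\perp_{j+1}|\le\frac12|u_j^\perp|_{Q(r_j)}+C\delta_j^{1/2}$ there. Worldlines move by $O(\sqrt{\tau_j})$ in $z$ during the step. The affine change has the form $z\mapsto(1+O(\sigma_j))z+O(\sqrt{\tau_j})$.
\item[(b)] The radius $r_{j+1}$ is the largest $r\le(1-\sigma_j^{1/2})r_j$ for which $|a^0_{j+1}-1|\le\ve$ and $|U_{j+1}|\le\ve$ on $Q(r)$.
\item[(c)] We have $r_{j+1}\ge cr_j$, $\sigma_j\to0$, and $U_j(0)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u_j$ has been constructed, with $\sigma_j$ much smaller than $\ve$. Suppose also that its scale-invariant derivatives of order at most $20$ are bounded by $C_1\ve$ on the real interval. Scale so that $\tau_j=1$.

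\emph{The real chart.} By Lemma \ref{lem:comp}, the flow exists up to $t_{j+1}$ and is $O(\ve)$-close in $C^{10}$ to the shrinking cylinder, except within distance $C|\log\ve|$ of the ends. Cut it off to the round cylinder near the ends. The equation $\partial_t\Phi=\Phi_*V$ is then a quasilinear parabolic system on $S^2\times\mathbb R$, which the identity solves up to an error $O(\ve)$. The contraction principle gives a solution $O(\ve)$-close to the identity in $C^8$. This yields a solution $u=O(\ve)$ of \eqref{eq:u} on $|z|\le r:=r_j-C|\log\ve|$.

\emph{The holomorphic extension.} We use Angenent's parameter trick \cite{An}. Cutting off $u$ gives a solution of \eqref{eq:u} on the whole cylinder with an $O(\ve)$ source supported in $|z|\ge r-1$. Choose a smooth function $\chi$ with $|\chi'|\le1$, bounded higher derivatives, and
\[
(r-4-|x|)_+\le\chi(x)\le(r-2-|x|)_+ .
\]
Substitute $z=x+\kappa\chi(x)$, so that $\partial_z=(1+\kappa\chi')^{-1}\partial_x$. For complex $\kappa$ with $|\kappa|<1/2$, the new equation is uniformly parabolic and has the same source. Its initial value is $O(\ve)$ and holomorphic in $\kappa$. So it has a unique $O(\ve)$ solution, holomorphic in $\kappa$, and for real $\kappa$ this solution is $u(x+\kappa\chi(x))$. Hence $u$ extends holomorphically to $Q(r-4)$.

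\emph{The estimates.} On $Q((1-2\delta_j^{1/2})r_j)$, \eqref{eq:Z} gives $\Zc(u)=O(\delta_j^{1/2})$. For each such $z$ we regard \eqref{eq:u} as an equation on $S^2$. By \eqref{eq:N} we obtain \eqref{eq:step} with $C\sigma_j$ on the right, together with
\[
|u^\perp(s_{j+1})|\le(e^{-3/2}+C\ve)|u_j^\perp|+C\delta_j^{1/2}.
\]
In particular $|u|\le C\ve$ with a constant independent of $C_1$, so interior estimates restore the derivative bounds with a universal $C_1$. The affine change has the stated form, and by Cauchy's estimates it alters $u^0$ by $O(\sigma_j^{1/2})$ on $Q((1-\sigma_j^{1/2})r_j)$. This proves (a). We take (b) as the definition of $r_{j+1}$.

\emph{Starting the induction.} Fix a small $\delta_*$. At a late time, Lemma \ref{lem:horn}(c) provides a real chart with $u=o(1)$ on a very long interval. Carry out one step using the substitution $z=x+\kappa(s-s_j)\chi(x)/3$, with a fixed large $r$. This needs only real initial data and adds a bounded drift term. It yields $u_{j+1}=o(1)$ on $Q(\sqrt{\tau_{j+1}}/\delta_*)$.

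\emph{Continuing the induction.} For real $|z|\le r_j/2$ we have $\tau_jR=(1+U_j)^{-1}+O(\sigma_j)$. Hence $U_j(0)=O(\sigma_j)+o(1)$, and Cauchy's estimates give $r_{j+1}\ge cr_j$.

Now fix $\delta'>0$, and suppose that $\delta_j\ge\delta'$ with $j$ large. By Lemma \ref{lem:horn}(c), $U_j=O(\sigma_j)+o(1)$ on the whole segment $|z|\le r_j/2$. By the two-constants theorem, $e^3|U_j|\le\ve/2$ on $Q(r_j/2)$. By the Schwarz lemma, $|a_j^0-1|\le(1-c)\ve$ there. So $r_{j+1}\ge r_j/2$, and $\delta_{j+1}\le\delta_j/2$.

Taking $\delta'=c\delta_*$, we see that $\delta_j\le\delta_*$ and $\sigma_j\le C\delta_*^{1/2}$ for all $j$, so the induction continues. As $\delta'$ is arbitrary, $\delta_j\to0$, and then $\sigma_j\to0$.
\end{proof}

\subsection{Necks of infinite order}

\begin{lemma}\label{lem:finite}
The ratios $r_{j+1}/r_j$ do not tend to $1$.
\end{lemma}

\begin{proof}
Suppose that they do. Then $r_j=\tau_j^{o(1)}$, and $\sigma_j^{1/2}\le\tau_j^c$ for some small $c>0$. The affine changes therefore converge. In the limiting coordinate, $u$ is a single solution of \eqref{eq:u}, holomorphic on $Q((1-C\tau_j^c)r_j)$ during the $j$th step. We will show that
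\begin{equation}\label{eq:goal}
|U_k|_{Q((1-k^{-2})r_k)}\to0 .
\end{equation}

Granting this, \eqref{eq:riem}, \eqref{eq:step} and Lemma \ref{lem:charts}(b) give $r_{k+1}\ge(1-k^{-2})r_k$ for large $k$. So $\inf r_k>0$. Then all worldlines near $p$ remain in the charts, and $R\to\infty$ along each of them. This is impossible, because $p$ is a limit of worldlines which reach $\M_T$.

\emph{Step 1: comparison with a neck that collapses everywhere.} For functions on $[s_j,\infty)$, use the norm
\[
\|v\|=\sup_{i\ge j}\big(|v^0|+(\tau_j/\tau_i)^{1/4}|v^\perp|\big),
\]
where the $i$th term is taken on $[s_i,s_{i+1}]$. Measure sources with the weight $(\tau_j/\tau_i)^{1/4}$. Consider
\[
\partial_sv=\mathsf M'v+\Nc(v)+f,
\]
with the $a^0$ and $\perp$ components prescribed at $s_j$, and with the $U$ component integrated backward from $s=\infty$. By \eqref{eq:N}, this Lyapunov--Perron problem has a unique small solution for small data and $f$. The solution is Lipschitz and holomorphic in them.

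Take the data from $u(s_j)$. Start with $f=0$, and then repeatedly let $f$ be $\Zc$ of the previous solution, discarding a margin $\tau_j^{9/20}$ each time. By \eqref{eq:Z}, successive differences contract by the factor $C\tau_j^{1/20}$. After $\tau_j^{-1/20}$ repetitions we have a holomorphic $v_j$ which solves \eqref{eq:u} on $[s_j,\infty)$ with an error of norm at most $C\epsilon_j$. After decreasing $c$, it is defined on $Q((1-\tau_j^c)r_j)$, and its $U$ and $\perp$ components are at most $\tau_j^c$.

Let $D_j$ be the $U$ component of $(u-v_j)(s_j)$. The other components vanish. We claim that, for open $O\subset Q(r_{j+1}/2)$,
\begin{equation}\label{eq:D}
|D_{j+1}-e^3D_j|_{O^-}\le C\tau_j^c|D_j|_O+C\epsilon_j .
\end{equation}
Indeed, by \eqref{eq:N}--\eqref{eq:it}, $|u-v_j|_{O^-}\le C|D_j|_O+C\epsilon_j$ during the $j$th step. By the second line of \eqref{eq:N}, the $U$ component of $(u-v_j)(s_{j+1})$ is then $e^3D_j$, up to the error allowed in \eqref{eq:D}.

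Next, $v_j$ and $v_{j+1}$ both solve the Lyapunov--Perron problem on $[s_{j+1},\infty)$ with $f=\Zc(v)+O(\epsilon_j)$. Their data differ by at most $C|D_j|_O+C\epsilon_j$. By \eqref{eq:it}, $\|v_j-v_{j+1}\|$ obeys the same bound. By the second line of \eqref{eq:N} and by \eqref{eq:Z}, their $U$ components differ by at most the right side of \eqref{eq:D}. This proves the claim.

\emph{Step 2: the low Taylor coefficients of $D_k$ are small.} Fix a large $k$, and let $\zeta$ now be the Riemann map of the domain of $D_k$. By \eqref{eq:riem}, the set in \eqref{eq:goal} lies in $|\zeta|\le1-\eta$, where $\eta=k^{-C}$. Put $n_0=\lceil k/\eta\rceil$. For $j\ge k$, write $D_j=\sum d_{j,n}\zeta^n$ and define the head and tail
\[
H_j(\rho)=\sum_{n\le n_0}|d_{j,n}|\rho^n,\qquad T_j(\rho)=\sum_{n>n_0}|d_{j,n}|\rho^n .
\]
The ratio $T_j/H_j$ is nondecreasing in $\rho$. As $D_k$ is bounded, $T_k(1-\eta)\le Ce^{-k}/\eta$. So \eqref{eq:goal} will follow once we rule out
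\begin{equation}\label{eq:head}
H_k(1-\eta)\ge\max\{T_k(1-\eta),\tau_k\}.
\end{equation}

Assume \eqref{eq:head}. Put $\rho_j=\kappa_jr_j/r_k$, where $\kappa_k$ is a small absolute constant and $\kappa_{j+1}=\kappa_j/(1+\tau_j^{c/2})$. Then $\rho_j\ge\tau_j^{1/2}$, and the disc $|\zeta|<\rho_j$ lies in $Q(r_{j+1}/2)$. We show by induction that
\[
T_j(\rho_j)\le2H_j(\rho_j),\qquad H_j(\rho_j)\ge2^{j-k}\rho_j^{n_0}\tau_k .
\]
For $j=k$ this holds with $T_k\le H_k$.

For the inductive step, apply \eqref{eq:D} on the disc of radius $(1+\tau_j^{c/2})\rho_{j+1}\le\rho_j$. Since $(1+\tau_j^{c/2})^{n_0}\le2$, we have $|D_j|\le6H_j(\rho_{j+1})$ there. Also $\epsilon_j\le\tau_j^cH_j(\rho_{j+1})$, because $n_0$ is at most a fixed power of $j$. By Cauchy's estimates, the head and tail of $D_{j+1}-e^3D_j$ at radius $\rho_{j+1}$ are at most $C\tau_j^{c/2}H_j(\rho_{j+1})$. So the ratio of tail to head increases by at most $C\tau_j^{c/2}$, and these increments have a small sum. Moreover $H_{j+1}(\rho_{j+1})\ge2H_j(\rho_{j+1})$. This completes the induction.

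Since $\rho_j=e^{-o(j)}$ and $n_0$ is fixed, $H_j(\rho_j)\to\infty$. But $H_j(\rho_j)\le(n_0+1)\sup|D_j|$ is bounded. So \eqref{eq:head} is false.
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}
The functions $F_j(x)=U_j(r_jx)$ form a normal family on $Q$, and their limits vanish at $0$. Suppose that $F_j\to F$ and $r_{j+k}/r_j\to\lambda_k$ along a subsequence. By \eqref{eq:step},
\[
F_{j+k}(x)\to e^{3k}F(\lambda_kx).
\]
If $\lambda_k<\lambda_{k-1}$, the Schwarz lemma shows that the constraint on $a^0$ in Lemma \ref{lem:charts}(b) is not the active one. The supremum of $e^{3k}|F(\lambda_kx)|$ on $Q$ is then exactly $\ve$, and the same follows for all larger $k$. In particular, Lemma \ref{lem:finite} shows that some limit $F$ is nonzero.

Let $m$ be the least order of vanishing of a nonzero limit. If the $m$th coefficient of a limit $F$ is nonzero, then $\lambda_k\to0$, and so $e^{3k}F(\lambda_kx)\to\pm\ve x^m$. This convergence is uniform among limits whose $m$th coefficient is bounded away from zero. Hence $F_j$ returns infinitely often to every neighborhood of $\pm\ve x^m$, for one choice of sign. Moreover, for each small such neighborhood there is $k_0$ such that, if $j$ is large and $F_j$ lies in it, then so does $F_{j+k}$ for $k_0\le k\le2k_0$. It follows that
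\[
F_j\to\pm\ve x^m,\qquad r_{j+1}/r_j\to e^{-3/m}.
\]
Since $\delta_j\to0$, we have $m\ge2$. The Schwarz lemma and \eqref{eq:step} give $a_j^0\to1$. Set $L=r_j(\tau/\ve\tau_j)^{1/m}$ during the $j$th step. Then $U\to\pm y^m$ on $|y|<10y_0$ for any sufficiently small $y_0$.

If $m\ge3$, the margin in \eqref{eq:it} is $o(r_j)$. On $Q(\kappa r_j)$ we have $|u|\le C\kappa^m+o(1)$. Apply \eqref{eq:N}--\eqref{eq:it} to the $\perp$ component of \eqref{eq:u}, with $v=u^0$. This gives
\[
|u^\perp_{j+1}|_{Q(\kappa r_{j+1})}\le\big(e^{-3/2}+C\kappa^m+o(1)\big)|u_j^\perp|_{Q(\kappa r_j)}+C\epsilon_j,
\]
and a similar bound, with a constant factor, during the step. For small $\kappa$ we obtain the stated decay, after decreasing $y_0$.

It remains to fix the sign. Call the real region $y_0\le|y|\le9y_0$ the \emph{band}. Call each half of it positive or negative according to the sign of the limit of $U$. Near a point of the band, the rescaled slices converge to a cylinder of squared radius $2(1\pm|y|^m)$. So Lemma \ref{lem:comp} gives the following.
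\begin{enumerate}
\item[(B)] A worldline which lies in a positive half of the band at a late time reaches $\M_T$, and stays $o(1)$-close to the corresponding shrinking cylinder. Along a worldline which lies in a negative half at a late time, $\tau R$ exceeds $2$ before time $T$.
\end{enumerate}
The worldlines of Lemma \ref{lem:horn}(b) which approximate $p$ must eventually leave $|y|<y_0$, and they can do so only through a positive half. So the sign is $+$ if $m$ is even. If $m$ is odd, we reverse $z$ if necessary. \qed

\subsection{The slices just before time $T$}
We call the region $|y|\le2y_0$ the \emph{central piece} of $p$.

\begin{proposition}\label{prop:global}
Fix $x_0\in\M_T$. There are finitely many $p_i\in\Pc$ and, for $t$ close to $T$, compact regions $K_t\subset\M_t$ with the following properties.
\begin{enumerate}
\item[(a)] The region $K_t$ contains the worldline of $x_0$ and the central pieces of the $p_i$, which are disjoint. Its boundary consists of the spheres $y=-2y_0$ of those $p_i$ whose order is odd.
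\item[(b)] Remove from $K_t$ the halves $y<0$ of the central pieces of odd order. Uniformly on what is left, $\tau^{1+k/2}|\nabla^k\Rm|\to0$ for $k\ge1$, and the eigenvalues of $2\tau\Rc$ are within $o(1)$ of $(\varrho,\varrho,0)$ for some $\varrho\in[0,1]$ depending on the point.
\end{enumerate}
\end{proposition}

\begin{proof}
Along a worldline in the charts of $p$, we have $z_{j+1}=(1+o(1))z_j+O(\sqrt{\tau_j})$. So either it stays within distance $O(\sqrt\tau)$ of $p$, or $|z_{j+1}/z_j|\to1$ for as long as it stays in the charts, in which case it reaches the band. By (B), no member of $\Pc$ meets the band at a late time.

Call two members of $\Pc$ equivalent if their distance is $O(\sqrt\tau)$. We have just seen that the equivalence classes are open, so there are finitely many. Let the $p_i$ represent them. If two central pieces met at a late time, the center of the shorter would lie in the region $|y|<5y_0$ of the longer, and the two would be equivalent. So the central pieces are disjoint.

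Fix a late time $t'$. On each positive side of each $p_i$, follow the sphere $|y|=2y_0$ forward from time $t'$ along worldlines. Define the \emph{tube} of $p_i$ at time $t$ to be the region between these two spheres if $m$ is even. If $m$ is odd, it is the region between the one such sphere and the current sphere $y=-2y_0$. Each point of a tube lies in the central piece or on a worldline that has visited a positive half of the band. By (B), these worldlines form horns in $\Sc$ at time $T$.

The horns cover $\Sc$ outside a compact set. To see this, take $x_i$ and $x_i'$ as in Lemma \ref{lem:horn}(a). The worldlines of the $x_i'$ subconverge to a member of $\Pc$. So they pass through a central piece at later and later times, and leave it on a positive side. Thus $x_i'$, and with it $x_i$, lies deep in a horn.

Let $K_t$ be the union of the tubes and the worldlines through the compact set $\{R\le R_0\}\cap(\Sc\cup C_0)$. Here $C_0$ is the component of $x_0$, and $R_0$ is large. Then (a) holds.

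Assertion (b) holds on the central pieces by Proposition \ref{prop:profile} and interior estimates. Consider next a worldline that visited a positive half of the band at time $T-\tau'$. If $\tau'/\tau$ stays bounded, (b) follows from (B). If $\tau'/\tau\to\infty$, then $\tau R\to0$, and (b) follows from (F1). The same is true on the rest of $K_t$.
\end{proof}

\section{An approximate solution in complex time}\label{sec:approx}

A \emph{complex metric} is a nondegenerate complex-valued symmetric two-tensor on a real manifold. Its connection and curvature are given by the usual formulas. For a warped product $N^2dz^2+2w\,g_S$, with $\partial_\varsigma=N^{-1}\partial_z$, the Ricci flow reads
\begin{equation}\label{eq:warp}
\partial_tw=w_{\varsigma\varsigma}-1,\qquad\partial_t\log N=\frac{w_{\varsigma\varsigma}}w-\frac{w_\varsigma^2}{2w^2}.
\end{equation}

\subsection{The Bryant soliton}
Let $B$ be the Bryant soliton \cite{Bry}, normalized so that $\Rc=\nabla^2f$ and $R+|\nabla f|^2=1$. Choose a radial coordinate $q\in\mathbb R$ with $\partial_q=\nabla f$, and write
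\[
B=n(q)^2dq^2+2\omega(q)g_S .
\]
The tip is at $q=-\infty$. Since $\nabla^2f=B/3$ there, $e^{q/3}$ is a smooth polar radius. Replacing $q$ by $q-t$ gives a Ricci flow.

\begin{lemma}\label{lem:bryant}
Let $\vartheta<\pi/2$. After a real translation of $q$, the functions $n$ and $\omega$ extend holomorphically to large $q$ with $|\arg q|<\vartheta$, and there
\[
n=1-\frac1{2q}+O(q^{-2}),\qquad\omega=q+O(q^{-1}).
\]
\end{lemma}

\begin{proof}
Put $\varphi=\omega_q/n$. Equation \eqref{eq:warp} and the identity $R=1-n^2$ give
\[
\frac{d\varphi}{d\omega}=\frac{1-n\varphi}{\varphi},\qquad1-n^2=\frac1\omega+\frac{\varphi^2}{2\omega^2}-\frac{2(1-n\varphi)}\omega .
\]
On the real axis, $n$ and $\varphi$ tend to $1$ as $\omega\to\infty$. The second equation expresses $n$ as an analytic function of $(\varphi,1/\omega)$ near $(1,0)$, with $n=1+O(1/\omega)$. The first becomes
\[
\frac{d\varphi}{d\omega}=-(\varphi-1)+O\big(|\varphi-1|^2+|\omega|^{-1}\big).
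\]
Integrating along rays from a large real $\omega$, we continue $\varphi$ to any sector of half-angle less than $\pi/2$, with $\varphi=1+O(1/\omega)$. By Cauchy's estimates, $1-n\varphi=O(\omega^{-2})$. Hence $dq/d\omega=1+O(\omega^{-2})$ and $n^2=1-1/\omega+O(\omega^{-2})$.
\end{proof}

Let $\alpha$ range over a compact subset of $\{\re\alpha>0\}$. Choose a smooth function $\psi$ increasing from $0$ for $\xi\le A_1$ to $1$ for $\xi\ge A_2$, with $A_1$ large and $|\xi\psi'|$ small. Let $B_\alpha$ be the complex metric on $\mathbb R^3$ obtained from $B$ by the substitution
\[
q=\xi\,\alpha^{\psi(\xi)},\qquad\xi\in\mathbb R .
\]
The arguments of $\alpha/(nq_\xi)^2$ and $\alpha/\omega$ are close to $(1-2\psi)\arg\alpha$ and $(1-\psi)\arg\alpha$. So $\partial_s-\alpha\Delta_{B_\alpha}$ is uniformly parabolic.

\subsection{Paths and contours}
Fix $x_0\in\M_T$. Take a small $\tau_0$ and rescale so that the slice at time $T-\tau_0$ has $\tau=1$. From now on, $o(1)$ refers to the limit $\tau_0\to0$. Constants may depend on $\M$, $T$ and $x_0$, but not on $\tau_0$ or on the parameter $\lambda$ below.

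Only the $p_i$ of odd order need special treatment. Each has its own $m\ge3$, $y_0$ and
\[
\delta=\sqrt{\tau_0}/L(\tau_0)=\tau_0^{\frac12-\frac1m+o(1)},\qquad E=1+\frac1m,
\]
and we suppress the index $i$. In the rescaled chart, $y=\delta z$.

Given a function $W$, with primes denoting $d/dz$, put $w_0=\tau+W$ and
\begin{equation}\label{eq:out}
G_{\rm out}=\Big(1-W''\log w_0-\frac{W'^2}{2w_0}\Big)^2dz^2+2w_0(1-W'')g_S .
\end{equation}
Suppose that $W$ has bounded derivatives in $y$ and that $\delta^2\ll|w_0|\le C$. Substitution shows that $G_{\rm out}$ satisfies the two equations \eqref{eq:warp} with errors $O(\delta^4/|w_0|^2)$ and $O(\delta^4/|w_0|^3)$, respectively.

We fit \eqref{eq:out} to the actual metric at $\tau=1$. Let $d\varsigma^2=a^0dz^2$. Define $W$, and a new holomorphic coordinate which we again call $z$, by
\[
1+W=\frac{1+U}{1-U_{\varsigma\varsigma}},\qquad
d\varsigma=\Big(1-U_{\varsigma\varsigma}\log(1+U)-\frac{U_\varsigma^2}{2(1+U)}\Big)dz .
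\]
This changes $y$ by $o(1)$. By Proposition \ref{prop:profile}, on $|y|<4y_0$ and at $\tau=1$,
\begin{equation}\label{eq:fit}
(g-G_{\rm out})^0=O(\delta^4)=o(\delta^{2E}),\qquad(g-G_{\rm out})^\perp=O(\tau_0^{\frac12-\frac1{2m}})=o(\delta^E).
\end{equation}
We regard $W$ as a function of $y$. Keeping it unchanged on $|y|\le3y_0$, we extend it smoothly to $y\ge-2$ so that $W\to y^m$ in $C^\infty$.

Now choose $s_1$ with $e^{-s_1}\le(y_0/10)^m$, and choose $\beta>0$ much smaller than $1/m$, for all the necks at once. Fix a smooth function $\theta(s)$ such that
\begin{itemize}
\item $\theta=0$ for $s\le s_1+1$, and $0\le\theta'\le\beta$ everywhere;
\item $\theta'\le\beta/100$ where $\theta\le1/2$;
\item $\theta'=\beta$ where $1\le\theta\le\pi/2+\beta$;
\item $\theta=\pi/2+2\beta$ for large $s$.
\end{itemize}
Define $S$ by $\theta(S)=\theta_*:=\pi/2+\beta/4$. For complex $\lambda$ with $|\lambda|<1$, we will solve the flow along the path
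\[
\tau_\lambda(s)=e^{-s+\lambda\theta(s)},\qquad0\le s\le S .
\]
Its speed is $\ell=dt/ds=\tau_\lambda(1-\lambda\theta')$.

For $y<0$ with $-W(y)\ge e^{-S-3}$, put $x=-\log(-W(y))$. The tip of the cap will be near $x=s$. We define a contour $Y_\lambda(y)$ which is $C^\infty$-close to the model
\begin{equation}\label{eq:model}
y\exp\big(\lambda\theta(-m\log|y|)/m\big).
\end{equation}
Where $x\le S+2$, it is the solution near \eqref{eq:model} of
\[
W(Y_\lambda)=-\tau_\lambda(x).
\]
For $y$ beyond the point where $x=S+3$ it equals \eqref{eq:model}, and we interpolate in between. Then $Y_\lambda$ is holomorphic in $\lambda$ and real for real $\lambda$. It equals $y$ where $x\le s_1+1$ and where $|y|\ge y_0/10$. Elsewhere it takes values in the disc $|y|<y_0$.

\subsection{The background metric}
Close each boundary component of $K_{T-\tau_0}$ with a ball, by letting $x$ run down to $-\infty$ and using $e^{x/3\delta^2}$ as polar radius. This gives a closed manifold $K$. We call the balls $\{y\le y_0\}$ the \emph{cap zones}. Put $\xi=(x-s)/\delta^2$. We define complex metrics $\gb_\lambda(s)$ on $K$ from three pieces.

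\emph{Away from the caps}, use $g+2(\tau_\lambda(s)-1)\Rc(g)$, where $g$ is the actual metric at $\tau=1$.

\emph{In a cap zone, for $\xi\ge\delta^{-1/2}$}, use $G_{\rm out}$ with $\tau=\tau_\lambda(s)$ and $z=Y_\lambda(y)/\delta$.

\emph{For $\xi\le2\delta^{-1/2}$}, use $P^2B_\alpha$. Here $P(s)$ is the value of $W'$ at the point $x=s$ of the contour, and
\[
\alpha(s)=\delta^2\ell/P^2=(1+o(1))\,m^{-2}\tau_\lambda^{2/m-1}(1-\lambda\theta').
\]
Note that $|\arg\alpha|\le(1-2/m)\theta_*+3\beta<\pi/2$.

We join the pieces by cutoff functions on $y_0/2\le y\le y_0$ and on $\delta^{-1/2}\le\xi\le2\delta^{-1/2}$. We also define a complex vector field
\[
X=\delta^{-2}(\alpha\partial_q-\partial_\xi),
\]
which is smooth and is supported in $\xi\le A_2$.

The natural length scale is $\rho$, where $\rho^2=\min\{1,\delta^2+(x-s)_+\}$ wherever $x$ is defined, and $\rho=1$ elsewhere. We use the weight
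\[
\Omega=(\delta^2/\rho^2)^{E\chi(y)},
\]
where $\chi$ is a cutoff equal to $1$ for $y\le y_0/5$, and to $0$ for $y\ge y_0/3$ and outside the cap zones. For $k=0,2$, let $|h|_k$ be the scale-invariant parabolic $C^{k,1/2}$ norm with respect to $\gb_0$ on a backward neighborhood of size $c\rho$. Both $\rho$ and $\Omega$ vary by bounded factors on such neighborhoods. Set
\[
\|h\|_k=\sup\big(\Omega^{-1}|h^0|_k+\Omega^{-1/2}|h^\perp|_k\big),
\]
where the bracket means $|h|_k$ outside the cap zones. The exponents are chosen so that every quadratic expression in $h$ is $O(\Omega)$.

\begin{proposition}\label{prop:approx}
The metrics $\gb_\lambda$ are holomorphic in $\lambda$ and Riemannian for real $\lambda$. They, their inverses and $\rho X$ are bounded with all derivatives at scale $\rho$. The operator $\partial_s-\ell\Delta_{\gb_\lambda}$ is uniformly parabolic, and
\[
\big\|\rho^2\big(\partial_s\gb_\lambda+2\ell\Rc(\gb_\lambda)-\Lie_X\gb_\lambda\big)\big\|_0=o(1).
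\]
\end{proposition}

\begin{proof}
\emph{Parabolicity.} By conjugation we may assume $\kappa=\operatorname{Im}\lambda\ge0$. Then $\arg(1-\lambda\theta')$ lies in $[-2\kappa\theta',-\kappa\theta'/2]$. By the choice of $\theta$,
\begin{equation}\label{eq:arg}
-2\beta\le\arg\ell-\vartheta\le\frac\pi2-\frac\beta4\qquad\text{whenever }0\le\vartheta\le\kappa\theta(s).
\end{equation}
By Proposition \ref{prop:global}(b), the first piece has eigenvalues close to $1$ and $1-\varrho+\varrho\tau_\lambda$ with respect to $g$. These are bounded away from zero, and \eqref{eq:arg} applies to their arguments.

For the second piece it suffices to consider $W=y^m$ and the contour \eqref{eq:model}, with $x=-m\log|y|$ for both signs of $y$. The argument of $\partial_yY_\lambda=e^{\lambda\theta(x)/m}(1-\lambda\theta'(x))$ lies in $[-\beta/50,\ \pi/6+\beta]$. By \eqref{eq:arg}, $\ell/(\partial_yY_\lambda)^2$ has positive real part. In the spherical directions, $w_0=\tau_\lambda(s)\pm\tau_\lambda(x)$, and the minus sign occurs only when $x>s$. If $x\le s$, then \eqref{eq:arg} applies with $\vartheta=\arg w_0$. If $x>s$, then $\tau_\lambda(x)/\tau_\lambda(s)=e^{-(1+O(\beta))(x-s)}$, so $\arg(\ell/w_0)=O(\beta)$. In both cases $|w_0|$ is comparable to $\rho^2$.

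The third piece was treated above. On the overlaps the pieces differ by $o(1)$, as we check next. The bounds on derivatives follow from the formulas.

\emph{The error.} By Proposition \ref{prop:global}(b), the connection of the first piece is $o(1)$-close to that of $g$, with all derivatives. So its error is $o(1)$. It is $o(1)$-close to the second piece on their overlap, and $\Omega=1$ throughout this region.

The scaled error of the second piece is invariant and $O(\delta^4/\rho^4)$. This is $o(\Omega)$, because $E<2$ and $\xi\ge\delta^{-1/2}$.

If $P$ and $\alpha$ were constant, the third piece would solve the equation exactly, since $2\Rc(B)=\Lie_{\partial_q}B$. Their variation produces a scaled error $O(\rho^2)=O(\delta^{3/2})$.

On the last overlap, $w_0=P^2q(1+O(\rho^2))$ and $dz=P(1+O(\rho^2))dq$. By Lemma \ref{lem:bryant}, the two pieces differ there by
\[
O\big(\rho^2+\delta^2|\log\delta|+\xi^{-2}\big)=O(\delta),
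\]
with all scaled derivatives. Since $\Omega\ge c\delta^{E/2}$ for $\xi\le2\delta^{-1/2}$, the last two errors are $o(\Omega)$.
\end{proof}

\section{The linearized equation}\label{sec:lin}

We will solve
\begin{equation}\label{eq:G}
\partial_sG=\ell\big(-2\Rc(G)+\Lie_{V(G)}G\big)+\Lie_XG+F
\end{equation}
on $K$, for a source $F$ to be chosen later. Let $V_1(G)$ be DeTurck's vector field relative to $\gb_\lambda$. We put $V=V_1-\chi_0V_1(x_0)$, where $\chi_0$ is a cutoff equal to $1$ near $x_0$, supported in a coordinate ball of unit size. Thus $V(x_0)=0$, and the gauge does not move $x_0$. The linearization of \eqref{eq:G} at $\gb_\lambda$ is
\[
\mathsf Lh=\partial_sh-\ell\Delta_Lh-\Lie_Xh+(\text{a nonlocal first-order term supported near }x_0).
\]
Its principal symbol is scalar. By Proposition \ref{prop:approx}, the existence theory and Schauder estimates for parabolic systems \cite{Ei} apply, uniformly at scale $\rho$.

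We need Liouville theorems for its two blow-up limits. In both, $\re\alpha>0$, and either $h=h^0$ and $E'=E$, or $h=h^\perp$ and $E'=E/2$.

\begin{lemma}\label{lem:cyl}
Suppose that $h$ is a symmetric two-tensor on $S^2\times\mathbb R$ which solves
\[
\partial_sh=\alpha^{-1}\partial_z^2h+(2|s|)^{-1}\Delta_L^{S^2}h,\qquad s\le-1,
\]
and that $|h|\le C|s|^{-E'}$ with respect to $dz^2+2|s|g_S$. Then $h=0$.
\end{lemma}

\begin{proof}
In orthonormal components, the solution operator from $s'$ to $s$ is $(s'/s)^{\mathsf M}$, composed with convolution in $z$ by a complex Gaussian of bounded $L^1$ norm. By \eqref{eq:spec}, its norm on bounded sections is at most $Cs'/s$ in the first case and at most $C$ in the second. Let $s'\to-\infty$, and recall that $E>1$.
\end{proof}

On the Bryant soliton, put
\[
\mathsf A=\Delta_L+\Lie_{\nabla f}=\Delta+\nabla_{\nabla f}+2\Rm .
\]
We use the same letter for this operator on $B_\alpha$, where we measure tensors with the real metric $B_1$.

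\begin{lemma}\label{lem:liouville}
Suppose that $\partial_sh=\alpha\mathsf Ah$ on $B_\alpha$ for $s\le0$, and that $|h|\le C(1+\xi_+)^{-E'}$. Then $h=0$.
\end{lemma}

\begin{proof}
Suppose that $h\ne0$.

\emph{Step 1: there is an eigentensor.} Let $\mathfrak m(s)$ be the supremum of $(1+\xi_+)^{E'}|h|$ over times up to $s$. There is $\xi_*$ such that, for every solution of this kind,
\begin{equation}\label{eq:conc}
(1+\xi_+)^{E'}|h(s)|\le\mathfrak m(s)/2\qquad\text{where }\xi\ge\xi_* .
\end{equation}
Otherwise, rescaling at points with $\xi\to\infty$, in coordinates moving along the curves $\xi+s=\text{const}$, would contradict Lemma \ref{lem:cyl}. By Schauder estimates, the weighted time derivative of $h$ along these curves is at most $C\mathfrak m$. So $\mathfrak m(s+\kappa)\le(1+C\kappa)\mathfrak m(s)$ for small $\kappa$. Hence $\mathfrak m>0$, and $\log\mathfrak m$ is Lipschitz and nondecreasing.

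For small $\eta>0$, let $s_\eta$ maximize $\log\mathfrak m(s)-\eta(s+\eta^{-2})^2$. Then $s_\eta=-\eta^{-2}+O(\eta^{-1})$, and
\[
\mathfrak m(s_\eta+s)\le\mathfrak m(s_\eta)e^{\gamma_\eta s+\eta s^2}\qquad\text{for some }\gamma_\eta\in[0,C].
\]
By \eqref{eq:conc}, the weighted size of $h$ reaches $\frac34\mathfrak m(s_\eta)$ at a point with $\xi\le\xi_*$, at some time $s_\eta'\le s_\eta$. Divide by $\mathfrak m(s_\eta)$, translate $s_\eta'$ to $0$, and let $\eta\to0$. We obtain a nonzero eternal solution, again called $h$, such that $e^{-\gamma s}h$ is bounded in the weighted norm. Here $\gamma=\lim\gamma_\eta\ge0$ if $s_\eta-s'_\eta$ stays bounded, and $\gamma=0$ otherwise.

Choose $\beta_0$ in the support of the Fourier transform in $s$ of $e^{-\gamma s}h$. Convolution in $s$ gives nonzero solutions of the same kind whose transforms are supported arbitrarily near $\beta_0$. Normalize and translate them, and pass to a limit, which is nonzero by \eqref{eq:conc}. A bounded function whose transform is supported at $\beta_0$ is a multiple of $e^{i\beta_0s}$. So, with $\mu=\gamma+i\beta_0$, there is $k\neq0$ such that
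\[
\mathsf Ak=\Lambda k,\qquad\Lambda=\mu/\alpha,\qquad\re\mu\ge0,\qquad|k|\le C(1+\xi_+)^{-E'} .
\]
Note that $\Lambda\notin(-\infty,0)$. By projection, we may assume that $k$ has a single degree $l$ under $SO(3)$. In the first case $l=0$, and in the second $l\ge1$.

\emph{Step 2: return to the real soliton.} This is an instance of complex scaling \cite{AgC}. In orthonormal components, $k$ solves a finite-dimensional system
\[
k''+(1+O(q^{-1}))k'+\big(q^{-1}\mathsf M-n^2\Lambda+O(q^{-3/2})\big)k=0,
\]
where now $'=d/dq$. The coefficients are holomorphic on a sector containing both the real axis and the contour. So $k$ continues to the sector, and it defines a smooth eigentensor on the real soliton. On the contour, $k'$ obeys the same bound as $k$.

The characteristic roots are $\kappa_\pm=\frac12(-1\pm\upsilon)$, where $\upsilon=\sqrt{1+4\Lambda}$ has positive real part. Write $k=k_++k_-$ and $k'=\kappa_+k_++\kappa_-k_-$. Then
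\[
k_\pm'=\kappa_\pm k_\pm+b_{\pm+}k_++b_{\pm-}k_-,\qquad b_{\pm\pm},\ b_{\pm\mp}=O(q^{-1}).
\]
If $\mu=0$, then $b_{++}=-\mathsf M/q+O(q^{-3/2})$. The Riccati equation
\[
\Pi'=\upsilon\Pi+b_{+-}+b_{++}\Pi-\Pi b_{--}-\Pi b_{-+}\Pi
\]
has a holomorphic solution $\Pi=O(q^{-1})$ for large $q$ in the sector. It is found by the contraction principle, integrating from infinity along horizontal rays. The function $\hat k=k_+-\Pi k_-$ satisfies
\[
\hat k'=\big(\kappa_++b_{++}+O(q^{-2})\big)\hat k .
\]

We claim that $\hat k=0$. Suppose first that $\mu\ne0$. The number $\zeta=\alpha\kappa_+$ solves $\zeta^2/\alpha+\zeta=\mu$. It cannot be purely imaginary, since then $\re\mu=-|\zeta|^2\re(1/\alpha)<0$. It has positive real part for large real $\mu$, and hence for all $\mu\neq0$ with $\re\mu\ge0$. So a nonzero $\hat k$ would grow exponentially along the contour $q=\alpha\xi$.

If $\mu=0$, then by \eqref{eq:spec} a nonzero $\hat k$ would satisfy $|\hat k|\ge c/\xi$ on the contour when $l=0$, and $|\hat k|\ge c$ when $l\ge1$. Each of these alternatives contradicts the decay of $k$, which proves the claim.

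It follows that $k_-'=(\kappa_-+O(q^{-1}))k_-$. On the real axis, therefore,
\[
|k|+|k'|\le Cq^Ce^{-(1+\re\upsilon)q/2}.
\]

\emph{Step 3: the maximum principle.} Since $f=q+O(\log q)$, $k$ lies in $H^1(e^f)$. The operator $\mathsf A$ is symmetric for the measure $e^f$. So $\Lambda$ is real, hence $\Lambda\ge0$, and we may take $k$ real.

We finish as in \cite{Br1}. The inequality of Anderson and Chow \cite{AC} states that $R\langle\Rm(k),k\rangle\le|\Rc|^2|k|^2$ in dimension three. Combined with $\Delta R+\nabla_{\nabla f}R+2|\Rc|^2=0$, it gives
\[
\big(\Delta+\nabla_{\nabla f+2\nabla\log R}\big)\frac{|k|^2}{R^2}\ge0 .
\]
As $|k|/R\to0$ at infinity, $k=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:linear}
There is $C$ such that, for small $\tau_0$, all $|\lambda|<1$, and all $h$ on $K\times[s',s'']$ with $[s',s'']\subset[0,S]$,
\[
\|h\|_2\le C\big(\|h(s')\|_2+\|\rho^2\mathsf Lh\|_0\big).
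\]
\end{proposition}

\begin{proof}
It suffices to prove this on intervals of some fixed small length. If it fails, there is a sequence along which $\tau_0\to0$, $s''-s'\to0$ and $\|h\|_2=1$, while the bracket on the right tends to zero.

Near the set where $\Omega\ne1$, the operator $\mathsf L$ commutes with $SO(3)$. So we may apply Schauder estimates to $h^0$ and $h^\perp$ separately. They give points, at times $s$, where the weighted size of one of the two is at least $c>0$. The quantity $(s-s')/\rho^2$ cannot tend to zero at these points, since the scaled time derivative is bounded and the initial values tend to zero. Hence $\rho\to0$ there, and the points lie in cap zones with $(x-s)_+\to0$.

Rescale by $\rho$ and divide by the weight at the point. A subsequence converges to a nonzero solution of a homogeneous equation. If the limit has a finite initial time, it vanishes there and we extend it by zero. So the limit is ancient.

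If $\xi$ stays bounded above, use $\xi$ and $s/\delta^2$ as coordinates. By the definitions of $\alpha$ and $X$, the limit solves $\partial_sh=\alpha\mathsf Ah$. This contradicts Lemma \ref{lem:liouville}.

If $\xi\to\infty$, let $x_*$ be the value of $x$ at the point. Use $\tilde z=(x-x_*)/\delta\rho$ and $\tilde s=(s-x_*)/\rho^2$ as coordinates. Then $\gb_\lambda/(\ell\rho^2)$ converges to $\alpha\,d\tilde z^2+2|\tilde s|g_S$, and the limit contradicts Lemma \ref{lem:cyl}.
\end{proof}

\begin{corollary}\label{cor:solve}
There are $\eta_0>0$ and $C$ such that the following holds for each $\eta\le\eta_0$ and all sufficiently small $\tau_0$. Prescribe $G(0)$, a source $F$, and a jump $I$ of $G$ at $s=s_1$, with
\[
\|G(0)-\gb_\lambda(0)\|_2+\|\rho^2F\|_0+\|I\|_2\le\eta .
\]
Then \eqref{eq:G} has a solution on $[0,S]$ with $\|G-\gb_\lambda\|_2\le C\eta$. On each interval $[0,s]$ it is the only solution with $\|G-\gb_\lambda\|_2\le2C\eta_0$. It is holomorphic in $\lambda$ if the data are.
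\end{corollary}

\begin{proof}
The equation for $h=G-\gb_\lambda$ sets $\mathsf Lh$ equal to the sum of $F$, the error in Proposition \ref{prop:approx}, and terms $\mathcal Q(h)$ which are at least quadratic. Since $|h|_2\le C\Omega^{1/2}\|h\|_2$ and $\Omega\le1$,
\[
\|\rho^2(\mathcal Q(h)-\mathcal Q(h'))\|_0\le C(\|h\|_2+\|h'\|_2)\|h-h'\|_2 .
\]
Apply Proposition \ref{prop:linear} and the contraction principle on $[0,s_1]$, and then on $[s_1,S]$.
\end{proof}

\section{Proof of Theorem \ref{thm:sector}}\label{sec:proof}

The caps of $K$ are artificial, so a solution on $K$ is not yet related to $\M$. We use the interval $[0,s_1]$, on which time is real, to replace them by the actual ones. The replacement is recorded in a source and a jump which do not depend on $\lambda$. If there are no caps, Steps 2--4 are not needed.

\emph{Step 1: initial data.} Outside the regions $y<-y_0$ of the cap zones, let $G_\lambda(0)$ be the actual metric at $\tau=1$, with the substitution $z=Y_\lambda(y)/\delta$ in the cap zones. This makes sense by Proposition \ref{prop:profile}. Interpolate to $\gb_\lambda(0)$ over $-3y_0/2\le y\le-y_0$. These data are holomorphic in $\lambda$, and \eqref{eq:fit} gives
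\[
\|G_\lambda(0)-\gb_\lambda(0)\|_2=o(1).
\]

\emph{Step 2: a model flow.} Apply Corollary \ref{cor:solve} with $\lambda=0$, $F=0$ and $I=0$. The solution is $o(1)$-close to $\gb_0$. It represents a Ricci flow $\gt$, whose worldlines are the integral curves of $\partial_s-\ell V-X$. Higher Schauder estimates bound the derivatives of its curvature at scale $\rho$. Where $\xi\ge A_2$, we have $X=0$ and $|V|=o(1/\rho)$. So along these worldlines the coordinates $x$ and $y$ change at the rate $o(\delta/\rho)$, and by $o(\delta)$ in total.

At $s=0$, $\gt$ agrees with the actual metric except where $y<-y_0$. Identify the two flows along worldlines. We claim that there is $A_0$ such that, for $s\le s_1$, the actual flow exists at all points of a cap zone with $y\ge-3y_0/4$ and $\xi\ge A_0$, and satisfies
\begin{equation}\label{eq:close}
e\le Ce^{-c\rho/\delta}
\end{equation}
there. Here $e$ is as in Lemma \ref{lem:comp}, and conditions on $\xi$ are void where $x$ is undefined.

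To see this, follow the model worldline of the point backward. Divide its history into steps on which the scale is comparable to $\rho_i=2^{i/2}\rho$, the last of which has $\rho_i\approx1$ and reaches $s=0$. At the $i$th division time, consider the region where $y$ is within $c\rho_i^2$ of its value on the worldline. The scale on this region is comparable to $\rho_i$. Followed along worldlines, each region lies inside the next earlier one with a margin of length at least $c\rho_i^2/\delta$. If $e_i$ is the supremum of $e$ on the $i$th region, Lemma \ref{lem:comp} gives
\[
e_{i-1}\le C\big(e_i+e^{-c\rho_i/\delta}\big).
\]
Since $e=0$ at $s=0$, summing gives \eqref{eq:close}. The smallness required in Lemma \ref{lem:comp} holds if $A_0$ is large. Outside the cap zones, a single application of the lemma shows that the actual flow exists up to $s_1$.

\emph{Step 3: the source.} Let $A\gg A_0$. Define $\hat g=\hat\chi g+(1-\hat\chi)\gt$ for $s\le s_1$. Here $\hat\chi$ is a cutoff which vanishes where $y\le-2y_0/3$ or $\xi\le A$. It equals $1$ where both $y\ge-y_0/2$ and $\xi\ge2A$, and outside the cap zones. By \eqref{eq:close}, $\hat g$ solves the Ricci flow with an error which is supported in the transition region and has scaled size $O(e^{-c\rho/\delta})$, with several derivatives.

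Now put $\hat g$ in the gauge of \eqref{eq:G}. That is, solve
\[
\partial_s\Phi=\Phi_*\big(\ell V(\Phi^*\hat g)+X\big)
\]
relative to the model worldlines, starting from the identity. This parabolic system on the closed manifold $K$ can be continued for as long as $G=\Phi^*\hat g$ remains close to $\gb_0$ in $C^{2,1/2}$. The metric $G$ solves \eqref{eq:G} with $\lambda=0$, where $F$ is the pullback of the error.

Suppose that $\|G-\gb_0\|_2\le2C\eta_0$ up to some time. In the cap zones, the scalar curvature is comparable to $\rho^{-2}$ in both gauges. So a worldline with $\xi\ge A$ in the model gauge has a comparable value of $\rho$ in the new gauge. It therefore avoids the support of $X$, and its coordinates $x$ and $y$ change by $O(\delta)$, as in Step 2. Consequently $F$ is supported in $x<s_1+\frac12$, and
\[
\|\rho^2F\|_0\le C\sup_{\xi\ge A}\xi^Ee^{-c\sqrt\xi}.
\]
For large $A$, Corollary \ref{cor:solve} improves the assumed bound. By continuity, $G$ exists on $[0,s_1]$ and these conclusions hold there.

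\emph{Step 4: the jump.} At $s=s_1$, the region $y\le-y_0/2$ has $\xi<0$. So $\hat g(s_1)$ is the actual metric wherever $\xi\ge2A$.

Rescale by $P(s_1)^{-2}$, and let $\tau_0\to0$ along a sequence. The model metrics converge to $B$. By (F2), the actual slices subconverge to a slice $g_\infty$ of a $\kappa$-solution. By \eqref{eq:close}, the identifications converge to a map $\iota$ from the end of $B$ with
\[
|\iota^*g_\infty-B|_{C^9}\le Ce^{-c\sqrt q}.
\]
The curvature of $g_\infty$ tends to zero along this end, so $g_\infty$ is a Bryant soliton by Brendle's theorem. Its scale is determined by the limit of $|\nabla R|/R^2$, so $g_\infty=B$.

Comparing scalar curvatures gives $q\circ\iota=q+O(q^{-N})$ in $C^6$, for every $N$. So $\iota$ preserves $\partial_q$ up to such errors, and its angular part converges at the same rate to an isometry of $S^2$. Thus $\iota$ is $O(q^{-10})$-close in $C^5$ to an isometry of $B$, with a constant independent of $A$.

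Interpolate between this isometry and $\iota$ over $3A\le\xi\le4A$, and transfer the result back along the sequence. For all small $\tau_0$ we obtain a local diffeomorphism from all of $K$ into the actual slice. It agrees with the previous identification for $\xi\ge4A$. The pulled-back metric $g^+$ differs from $\hat g(s_1)$ by $O(A^{-1})+o(1)$ in the norm with weight $\Omega$. Put
\[
I=\Phi^*(g^+-\hat g(s_1)).
\]
As in Step 3, $I$ is supported in $x<s_1+\frac12$, and $\|I\|_2$ is as small as we please for large $A$.

\emph{Step 5: complex $\lambda$.} Fix $A$ large. Corollary \ref{cor:solve}, applied to the data $G_\lambda(0)$ and to the tensors $F$ and $I$ just constructed, gives solutions $G_\lambda$ on $[0,S]$. They are holomorphic in $\lambda$ on the unit disc.

Suppose that $\lambda$ is real. Then $y\mapsto Y_\lambda(y)$ defines a diffeomorphism $\Psi_\lambda$ of $K$. For $s\le s_1$, it is the identity near $x_0$ and on the supports of $F$, $I$ and $X$. We also have $\gb_\lambda=\Psi_\lambda^*\gb_0$ for $s\le s_1$, and $G_\lambda(0)=\Psi_\lambda^*G_0(0)$. By uniqueness, $G_\lambda=\Psi_\lambda^*G_0$ up to and including the jump. So $G_\lambda$ represents the actual flow near $x_0$ for $s\le s_1$. Immediately after the jump, it is the pullback of the actual slice by a local diffeomorphism of all of $K$.

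For $s\ge s_1$ there is no source. Up to diffeomorphisms fixing $x_0$, $G_\lambda$ is then a smooth Ricci flow on the closed manifold $K$, in the time $\tau_\lambda(s)$. By forward uniqueness and (F1), it is the pullback of the actual flow.

For complex $\lambda$, evolve the frame at $x_0$ from its actual value at $s=0$ by
\[
\partial_se_i=\ell\big(\Rc(e_i)-\nabla_{e_i}V\big).
\]
For real $\lambda$, this is the frame used to define $J_k$. The components of $\nabla^k\Rm(G_\lambda)$ at $(x_0,S)$ in this frame are holomorphic in $\lambda$. By interior estimates they are bounded by constants $C_k$. For real $\lambda$ they equal
\[
\tau_0^{1+k/2}J_k\big(\tau_0e^{-S+\lambda\theta_*}\big).
\]

Thus $J_k$, as a function of $\log\tau$, extends holomorphically to the disc of radius $\theta_*$ about $\log\tau_0-S$, and is bounded there by $C_k|\tau|^{-1-k/2}$. This holds for all small $\tau_0$. The extensions agree on overlaps, because they agree on the real axis. The discs cover a half-strip of half-width $\theta_*=\pi/2+\beta/4$, and this half-strip is the required sector. \qed

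\begin{thebibliography}{99}

\bibitem{AgC} J. Aguilar and J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. \textbf{22} (1971).

\bibitem{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations \textbf{23} (2005).

\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem{AIK} S. Angenent, J. Isenberg and D. Knopf, \emph{Degenerate neckpinches in Ricci flow}, J. Reine Angew. Math. \textbf{709} (2015).

\bibitem{BK} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. \textbf{228} (2022).

\bibitem{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

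\bibitem{Br1} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013).

\bibitem{Br2} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020).

\bibitem{Bry} R. Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, preprint (2005).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem{DH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.

\bibitem{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem{Ei} S. D. Eidelman, \emph{Parabolic systems}, North-Holland, 1969.

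\bibitem{KL} B. Kleiner and J. Lott, \emph{Singular Ricci flows I}, Acta Math. \textbf{219} (2017).

\bibitem{K1} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem{K2} B. Kotschwar, \emph{Ricci flow and the holonomy group}, J. Reine Angew. Math. \textbf{690} (2014).

\bibitem{K3} B. Kotschwar, \emph{A local version of Bando's theorem on the real-analyticity of solutions to the Ricci flow}, Bull. Lond. Math. Soc. \textbf{45} (2013).

\bibitem{K4} B. Kotschwar, \emph{Time-analyticity of solutions to the Ricci flow}, Amer. J. Math. \textbf{137} (2015).

\bibitem{K5} B. Kotschwar, \emph{Ricci flows which terminate in cones}, arXiv:2401.00607.

\bibitem{KW} B. Kotschwar and L. Wang, \emph{Rigidity of asymptotically conical shrinking gradient Ricci solitons}, J. Differential Geom. \textbf{100} (2015).

\bibitem{LMS} D. Lutz, M. Miyake and R. Sch\"afke, \emph{On the Borel summability of divergent solutions of the heat equation}, Nagoya Math. J. \textbf{154} (1999).

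\bibitem{Ma} K. Masuda, \emph{Analytic solutions of some nonlinear diffusion equations}, Math. Z. \textbf{187} (1984).

\end{thebibliography}

\end{document}
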